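\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\parskip=\smallskipamount

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\gf}{{\mathfrak g}}
\newcommand{\kf}{{\mathfrak k}}
\newcommand{\pf}{{\mathfrak p}}
\newcommand{\nf}{{\mathfrak n}}
\newcommand{\hf}{{\mathfrak h}}
\newcommand{\Sf}{{\mathfrak S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cD}{{\mathcal D}}
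\newcommand{\cA}{{\mathcal A}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\ba}{\backslash}
\newcommand{\cu}{\mathrm{cus}}
\newcommand{\nc}{\mathrm{nc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The remainder in Weyl's law]{The remainder in Weyl's law for the cuspidal spectrum of $\SL_n$ and of lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a subgroup of finite index of $\SL_n(\Z)$, $n\ge3$, and let $d$ be the dimension of $\SL_n(\R)/\SO(n)$. We show that the cusp forms for $\Gamma$ of any fixed $\SO(n)$-type obey Weyl's law with remainder $O(\lambda^{(d-1)/2}/\log\lambda)$. We also prove Weyl's law with a power saving, for every $K$-type, for all irreducible non-uniform lattices of higher rank, congruence or not, and for non-uniform congruence lattices of rank one in dimension at least three. In particular, every irreducible lattice of higher rank is essentially cuspidal, as conjectured by Sarnak.
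\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $\bG$ be a connected, simply connected, almost $\Q$-simple group which is isotropic over $\Q$. Put $G=\bG(\R)$, and let $\Gamma\subset G$ be commensurable with $\bG(\Z)$. The quotient $\Gamma\ba G$ is not compact, and the cusp forms on it are embedded in a large continuous spectrum. This paper is concerned with the precision to which they can nevertheless be counted.

We first fix some notation. Let $K$ be a maximal compact subgroup of $G$. Give $X=G/K$ the metric defined by the Killing form, and put $d=\dim X$. Let $Z$ be the center of $G$ and $Z_\Gamma=Z\cap\Gamma$. Let $(\sigma,V_\sigma)$ be an irreducible unitary representation of $K$. We always assume that $\sigma$ is trivial on $Z_\Gamma$, since otherwise the space
$$L^2(\Gamma\ba G,\sigma)=(L^2(\Gamma\ba G)\otimes V_\sigma)^K$$
is zero. The negative of the Casimir element induces a selfadjoint operator $\Delta_\sigma$ in this space. Let $N^\Gamma_{\cu}(\lambda,\sigma)$ be the number of eigenvalues $\le\lambda$ of $\Delta_\sigma$ on the subspace of cusp forms, counted with multiplicity. Weyl's law is the assertion that $N^\Gamma_{\cu}(\lambda,\sigma)$ is asymptotic to
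$$\cW(\lambda)=c_\sigma\vol(\Gamma\ba X)\lambda^{d/2},\qquad c_\sigma=\frac{\dim\sigma}{(4\pi)^{d/2}\Gamma(d/2+1)}.$$

For congruence subgroups of $\SL_2(\Z)$ and trivial $\sigma$ this is due to Selberg \cite{Se}. His formula has secondary terms of order $\sqrt\lambda\log\lambda$ and $\sqrt\lambda$, and a remainder $O(\sqrt\lambda/\log\lambda)$. Donnelly \cite{Do} showed that $\cW(\lambda)$ is always an asymptotic upper bound. Sarnak \cite{Sa} conjectured that for trivial $\sigma$ this bound is attained by every irreducible lattice of higher rank. Miller \cite{Mil} treated $\SL_3(\Z)$. M\"uller \cite{Mu1} proved Weyl's law for principal congruence subgroups of $\SL_n(\Z)$ and all $\sigma$, and asked for estimates of the remainder.

The subsequent work goes in two directions. The first uses the trace formula and $L$-functions. For $\SL_n$ and trivial $\sigma$, Lapid and M\"uller \cite{LM} obtained the remainder $O(\lambda^{(d-1)/2}(\log\lambda)^{\max(n,3)})$ for sufficiently small congruence subgroups. Matz and Templier \cite{MT} obtained a power saving for the full modular group. The best result is that of Finis and Matz \cite{FM}, again for trivial $\sigma$. It is $O(\lambda^{(d-1)/2})$ for $n\ge4$, with an additional factor $(\log\lambda)^2$ for $n=3$, and it extends to split classical groups and $G_2$. (The bound $O(\lambda^2)$ for $\SL_3(\Z)$ is asserted in the preprint \cite{CHMT}.) For arbitrary $\sigma$, M\"uller \cite{Mu2} proved Weyl's law without remainder under a hypothesis on $L$-functions which is known for several families of groups.

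The second direction uses Hecke operators. It was opened by Lindenstrauss and Venkatesh \cite{LV}, whose theorem is stated for congruence subgroups of split adjoint groups and trivial $\sigma$. Maiti \cite{Mai} extended it to all $\sigma$. Finis and Lapid \cite{FL2} obtained a power saving for congruence subgroups of simply connected Chevalley groups and trivial $\sigma$.

Our first result gives, for all $n\ge3$ and all $\sigma$, the remainder that Selberg found for $n=2$ and that B\'erard \cite{Be} found for compact manifolds of non-positive curvature.

\begin{theo}\label{thA}
Let $n\ge3$, and let $\Gamma\subset\SL_n(\R)$ be commensurable with $\SL_n(\Z)$. For every irreducible unitary representation $\sigma$ of $\SO(n)$ which is trivial on $Z_\Gamma$ we have
\begin{equation}\label{sharp}
N^\Gamma_{\cu}(\lambda,\sigma)=\cW(\lambda)+O\Bigl(\frac{\lambda^{(d-1)/2}}{\log\lambda}\Bigr)
\end{equation}
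as $\lambda\to\infty$. The same formula holds for the full discrete spectrum.
\end{theo}

Our second result concerns arbitrary groups. Its proof does not use $L$-functions or the trace formula.

\begin{theo}\label{thB}
Let $\bG$, $\Gamma$ and $\sigma$ be as above, with $\bG\ne\SL_2$.
\begin{enumerate}
\item[(a)] We have $N^\Gamma_{\cu}(\lambda,\sigma)\le\cW(\lambda)+O(\lambda^{(d-1)/2}/\log\lambda)$.
\item[(b)] There exists $\delta>0$, depending only on $\bG$, with the following property. If $G$ has real rank at least two, or if $\Gamma$ contains a congruence subgroup of $\bG(\Q)$, then
$$N^\Gamma_{\cu}(\lambda,\sigma)=\cW(\lambda)+O(\lambda^{(d-\delta)/2}).$$
\end{enumerate}
\end{theo}

Together with the arithmeticity theorem, this proves Sarnak's conjecture in the form in which it is recalled in the introduction of \cite{Mu1}. (For uniform lattices the statement is classical.)

\begin{cor}\label{corC}
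Let $X$ be a symmetric space of non-compact type and rank at least two. Let $\Gamma$ be an irreducible non-uniform lattice in the identity component of its isometry group. Then the cuspidal spectrum of the Laplacian of $\Gamma\ba X$ satisfies Weyl's law with a power saving.
\end{cor}

One expects (\ref{sharp}) for all the lattices in Theorem \ref{thB}(b). For general $\bG$ we prove only its upper half. Proposition \ref{transfer} reduces the lower half to an estimate for the cuspidal heat trace, which we establish for $\SL_n$. We do not bound the residual spectrum of a general group, and we do not claim that (\ref{sharp}) gives the true order of the remainder.

We now explain the method. We integrate the spectral function of $\Delta_\sigma$, up to $\lambda=T^2$, over the part of $\Gamma\ba X$ of height at most a large power of $T$. This region carries almost all the mass of the cusp forms. Pre-trace formulas on truncated regions were used for this purpose in \cite{Mil} and \cite{LV}. The new geometric input is a bound for the average number of elements of $\Gamma$ which move a point by at most $r$. It is of order $r^2$ up to logarithms, uniformly in the cusps and in the presence of torsion. This allows us to follow B\'erard and use the wave equation for times up to $\varepsilon\log T$. The outcome is the formula
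$$N^\Gamma_{\cu}(T^2,\sigma)+\cM(T)=\cW(T^2)+O(T^{d-1}/\log T),$$
in which $\cM(T)\ge0$ is the mass of the non-cuspidal spectrum in the truncated region.

Since $\cM(T)$ comes from a positive measure, it can be bounded with smooth test functions. For $\SL_n$ we use the heat kernel. The spectral estimates of \cite{Mu1} and the geometric results of \cite{FL1} then give $\cM(T)\ll T^{d-2+\varepsilon}$.

For a general group we use the relation, discovered in \cite{LV}, between the Archimedean and $p$-adic parameters of non-cuspidal forms. The idea of exploiting it by amplifying the non-cuspidal spectrum at many primes is due to Finis and Lapid \cite{FL2}. We construct an explicit amplifier which also works on the finite covers produced by the congruence subgroup problem. In place of the estimates for spherical functions in \cite{BP} and \cite{MT} we use a consequence of Bessel's inequality, which holds for every $K$-type.

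Section 1 collects the reduction theory that we need. In section 2 we count elements of small displacement, and in section 3 we derive the above formula. Section 4 bounds $\cM(T)$ for $\SL_n$, and section 5 treats general groups. The theorems are deduced in section 6.

\section{Preliminaries}

\subsection{}
Throughout, $\bG\neq\SL_2$, so that $d\ge3$. The groups $G$ and $K$ are connected, and $G$ has no compact factors. Hence in the Cartan decomposition $\gf=\kf\oplus\pf$ we have $\kf=[\pf,\pf]$, and $K$ fixes no nonzero vector of $\pf$. Let $o\in X$ be the base point. The map $V\mapsto\exp(V)o$ from $\pf$ to $X$ does not decrease distances. We fix a lattice $\cL\subset\gf_\Q$ which is stable under $\Ad\Gamma$.

The letters $c$ and $C$ denote positive constants which may change from line to line. When they occur as exponents of the parameters $H$ and $L$ below, they depend only on $\bG$. Implied constants may depend on $\Gamma$ and $\sigma$.

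We regard the elements of $L^2(\Gamma\ba G,\sigma)$ as $\Gamma$-invariant sections of the homogeneous bundle $E_\sigma\to X$. Let $\nabla$ be the canonical connection and put $D=(\nabla^*\nabla)^{1/2}$. The operators $D^2$ and $\Delta_\sigma$ differ by a constant. Let $\phi_1,\phi_2,\dots$ be an orthonormal basis of cusp forms with $D\phi_j=\mu_j\phi_j$, and put $N(T)=\#\{j:\mu_j\le T\}$. A bounded shift of $\lambda=T^2$ changes $\cW(\lambda)$ by $O(T^{d-2})$, so it suffices to study $N(T)$.

\subsection{}
Let $\bS$ be a maximal $\Q$-split torus, $A=\bS(\R)^0$ and $l=\dim A$. We may assume that the Lie algebra of $A$ lies in $\pf$. Fix a minimal rational parabolic subgroup containing $\bS$, and let $\nf_0$ be the Lie algebra of its unipotent radical. Denote by $m_\beta$ the multiplicity of a root $\beta$ of $\bS$, and by $\widetilde\beta$ the highest root.

We use the following facts from \cite{Bo}. There are a Siegel set $\Sf$ and finitely many $q\in\bG(\Q)$ such that the sets $q\Sf$ cover $\Gamma\ba G$. For any Siegel set, the fibres of $q\Sf\to\Gamma\ba G$ have bounded cardinality. Each element of $\Sf$ has the form $ag$, where $g$ lies in a fixed compact set and $a$ lies in
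$$A^+=\{a\in A:\alpha(a)\ge c_0\text{ for all simple roots }\alpha\}.$$
The Haar measure on $\Sf$ has density $\prod_{\beta>0}\beta(a)^{-m_\beta}$ in the variable $a$.

Define the height of $x\in\Gamma\ba G/K$ by
$$\hgt(x)=\max_{0\ne V\in\cL}|\Ad(x^{-1})V|^{-1},$$
and for $H\ge2$ put $Y(H)=\{x\in\Gamma\ba X:\hgt(x)\le H\}$. The lattice $\Ad(q^{-1})\cL$ is commensurable with one that is spanned by weight vectors. Hence $\hgt(qag)\asymp\widetilde\beta(a)$ on $q\Sf$. This has the following consequences, with a constant $r_0\ge1$.
\begin{enumerate}
\item[(Y1)] $Y(H)$ is covered by the images of $O((\log H)^l)$ balls $B(qa\,o,r_0)$, with $a\in A^+$ and $\widetilde\beta(a)\ll H$.
\item[(Y2)] A point of $q\Sf$ of height greater than $H$ satisfies $\alpha(a)\gg H^c$ for some simple root $\alpha$. In particular, the complement of $Y(H)$ has volume $O(H^{-c})$.
\end{enumerate}

\begin{lem}\label{cusp}
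The integral of $|\phi_j|^2$ over the complement of $Y(H)$ is $O((1+\mu_j^2)H^{-c})$.
\end{lem}

\begin{proof}
Let $x=ag\in\Sf$ with $\alpha(a)\gg H^c$. Let $N_P$ be the unipotent radical of the standard maximal parabolic subgroup defined by $\alpha$. Let $\Omega$ be a bounded fundamental domain, of volume one, for $q^{-1}\Gamma q\cap N_P$ in $N_P$. Since $\phi_j$ is cuspidal,
$$\phi_j(qx)=\int_\Omega\bigl(\phi_j(qx)-\phi_j(qnx)\bigr)\,dn.$$
We have $nx=x\exp(\Ad(x^{-1})\log n)$ and $|\Ad(x^{-1})\log n|\ll\alpha(a)^{-1}$. The derivatives of $\phi_j$ along $\kf$ are $O(|\phi_j|)$. Therefore
$$|\phi_j(qx)|^2\ll H^{-2c}\int_\Omega\int_0^1\bigl(|\nabla\phi_j|^2+|\phi_j|^2\bigr)(qn^sx)\,ds\,dn.$$
The sets $n^s\Sf$ lie in one larger Siegel set. We integrate over $x$ and use (Y2) and $\|\nabla\phi_j\|=\mu_j$.
\end{proof}

\subsection{}
For a relatively compact measurable set $Y\subset\Gamma\ba X$ define a measure on $[0,\infty)$ by
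$$\nu_Y(I)=\Tr\bigl(1_Y\,1_I(D)\,1_Y\bigr).$$
By elliptic regularity it has polynomial growth. Splitting $L^2(\Gamma\ba G,\sigma)$ into the cusp forms and their orthogonal complement, we get a decomposition $\nu_Y=\nu_Y^{\cu}+\nu_Y^{\nc}$ into positive measures.

Let $h$ be a Gaussian, or an even Schwartz function whose Fourier transform has compact support. Let $k_h$ be the kernel of $h(D)$ on $X$. Then
\begin{equation}\label{pretrace}
\int h\,d\nu_Y=\int_Y\sum_{\gamma\in\Gamma/Z_\Gamma}\tr\bigl(k_h(x,\gamma x)\gamma\bigr)\,dx.
\end{equation}

Let $\Gamma'\subset\Gamma$ have finite index, and let $Y'$ be the preimage of $Y$ in $\Gamma'\ba X$. Pull-back commutes with $D$ and with restriction to $Y$. It preserves the cusp forms, and also their orthogonal complement, because its adjoint preserves cusp forms. Hence
\begin{equation}\label{mono}
\nu^{\nc}_Y\le\nu^{\nc}_{Y'}.
\end{equation}
We use the same lattice $\cL$ for both groups, so that the sets $Y(H)$ correspond to each other.

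\section{Elements of small displacement}

For $x\in X$ let $n(x,r)$ be the number of $\gamma\in\Gamma$ with $\dist(x,\gamma x)\le r$, and let $n'(x,r)$ be the number of those which are not central. In this section we estimate the mean value of $n'(x,r)$.

If $\gamma x$ and $\gamma'x$ lie in one ball of radius $1/2$, then $\gamma^{-1}\gamma'$ is counted by $n(x,1)$. Covering a ball of radius $r$ by such balls, we get
\begin{equation}\label{doubling}
n(x,r)\ll e^{Cr}n(x,1).
\end{equation}

\begin{lem}\label{sublevel}
Fix $r_1>0$. For all $g\in G\setminus Z$ and $0<r\le1$ we have
$$\vol\{x\in B(o,r_1):\dist(x,gx)\le r\}\ll\Bigl(\frac{r}{\|\Ad g-1\|}\Bigr)^2.$$
\end{lem}

\begin{proof}
We may assume that the set is not empty. After conjugating $g$ by a bounded element and doubling $r_1$, we may assume that it contains $o$. Then $g=k\exp V$ with $k\in K$, $V\in\pf$ and $|V|\le r$. The claim is trivial if $\|\Ad g-1\|\ll r$, so we may assume that $\|\Ad g-1\|\ll\|\Ad k-1\|$.

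If $x=\exp(V')o$ belongs to the set, then $\dist(x,kx)\ll r$, and hence $|\Ad(k)V'-V'|\ll r$. Since $K$ is connected, $\Ad k$ acts on $\pf$ by an element of $\SO(\pf)$. So there is an invariant plane on which $\Ad k-1$ multiplies all lengths by the norm of $(\Ad k-1)|_\pf$. This norm is $\gg\|\Ad k-1\|$, because $\kf=[\pf,\pf]$. Thus the projection of $V'$ to the plane is $O(r/\|\Ad g-1\|)$, and the lemma follows.
\end{proof}

\begin{lem}\label{small}
Let $x_0=qa$ with $q$ as in \S1.2 and $a\in A^+$. Put $u(\gamma)=\|\Ad(x_0^{-1}\gamma x_0)-1\|$. There exists $u_0>0$, independent of $a$, such that for $0<u\le u_0$
$$\#\{\gamma\in\Gamma:0<u(\gamma)\le u\}\ll u^2\,n(x_0o,1).$$
\end{lem}

\begin{proof}
Conjugating $\Gamma$, we may assume that $q=1$. The group $\Gamma$ contains $\exp V$ for all $V$ in some lattice of $\nf_0$ which is spanned by root vectors. Counting those $V$ for which $|\Ad(a^{-1})V|$ is less than a small constant, we get
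\begin{equation}\label{lower}
n(a\,o,1)\gg\prod_{\beta>0}\beta(a)^{m_\beta}.
\end{equation}

Now let $0<u(\gamma)\le u\le u_0$. The characteristic polynomial of $\Ad\gamma$ has integer coefficients, and it is close to that of the identity. So for small $u_0$ we have $\Ad\gamma=\exp(\ad V)$ with $V\neq0$ nilpotent. The logarithmic series shows that $V$ lies in a fixed lattice of $\gf_\Q$ and that $|\Ad(a^{-1})V|\ll u$.

On the weight spaces with $\beta\le0$, the map $\Ad(a^{-1})$ is bounded below. Hence $V\in\nf_0$ if $u_0$ is small. It follows that there are $O(\prod_{\beta>0}(1+u\beta(a))^{m_\beta})$ such elements $\gamma$, and that there are none unless $\widetilde\beta(a)^{-1}\ll u$. By (\ref{lower}) it remains to show that under the latter condition
\begin{equation}\label{product}
\prod_{\beta>0}\bigl(u+\beta(a)^{-1}\bigr)^{m_\beta}\ll u^2.
\end{equation}

All factors are bounded, and those belonging to $\widetilde\beta$ are $O(u)$. If the root system is of type $A_1$, then $m_{\widetilde\beta}\ge2$, because $\bG\ne\SL_2$. This gives (\ref{product}). Otherwise the root space of $\widetilde\beta$ lies in $[\nf_0,\nf_0]$. So there are two linearly independent root vectors whose roots $\beta',\beta''>0$ have sum $\widetilde\beta$. They contribute
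$$(u+\beta'(a)^{-1})(u+\beta''(a)^{-1})\ll u+\widetilde\beta(a)^{-1}\ll u,$$
and again (\ref{product}) follows.
\end{proof}

\begin{prop}\label{mean}
For $H\ge2$ we have
$$\int_{Y(H)}n'(x,r)\,dx\ll(\log H)^l\cdot\begin{cases}r^2\log(2/r),&0<r\le1,\\ e^{Cr},&r\ge1.\end{cases}$$
\end{prop}

\begin{proof}
Let $B=B(x_0o,r_0)$ be one of the balls in (Y1). Put $B'=B(x_0o,r_0+1)$ and $n_0=n(x_0o,1)$. For each $x\in B$ there are at least $n_0$ elements $\gamma$ with $\gamma x\in B'$. So the integral over the image of $B$ is
$$\ll n_0^{-1}\int_{B'}n'(x,r)\,dx=n_0^{-1}\sum_{\gamma\in\Gamma\setminus Z}\vol\{x\in B':\dist(x,\gamma x)\le r\}.$$
By (\ref{doubling}), the sum has $O(e^{Cr}n_0)$ nonzero terms. This settles the case $r\ge1$.

For $r\le1$, Lemma \ref{sublevel} bounds each term by $O(\min(1,r/u(\gamma))^2)$. The terms with $u(\gamma)>u_0$ therefore contribute $O(n_0r^2)$. By Lemma \ref{small}, so do the terms with $u(\gamma)\le\min(r,u_0)$, and so do those in each dyadic range of $u(\gamma)$ between $r$ and $u_0$. Summing over the ranges and over the balls gives the result.
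\end{proof}

\section{Wave kernel estimates}

In this section we prove a local Weyl law which is uniform up to polynomial height. We begin with the Hadamard parametrix, in the form used by B\'erard \cite{Be}. For an even function $h$ put
$$\cF h(r)=(2\pi)^{-d}\int_{\R^d}h(|\xi|)e^{ir\xi_1}\,d\xi,\qquad \cD h(\mu)=-\frac{h'(\mu)}{2\mu}.$$

\begin{lem}\label{hadamard}
There are smooth sections $u_0,\dots,u_J$ of $E_\sigma\boxtimes E_\sigma^*$, with $u_0(x,x)=1$ and $|u_j(x,y)|\ll e^{C\dist(x,y)}$, which have the following property. Let $R\ge1$, and let $h$ be an even Schwartz function with $\widehat h$ supported in $[-R,R]$. Put $r=\dist(x,y)$. Then $k_h(x,y)=0$ for $r>R$, and
$$k_h(x,y)=\sum_{j=0}^Ju_j(x,y)\,\cF(\cD^jh)(r)+O\bigl(e^{CR}\|\widehat h\|_{L^1}\bigr).$$
\end{lem}

\begin{proof}
The first assertion is the finite speed of propagation. Use normal coordinates $V\in\pf$ at $y=o$, and trivialize $E_\sigma$ by radial parallel transport. The metric is $(\sinh(\ad V)/\ad V)^2\ge1$. Up to sign, the connection form is $d\sigma\circ(\cosh(\ad V)-1)/\ad V$. Hence the volume density $\Theta\ge1$, the coefficients of $D^2$, and their derivatives of any fixed order are $O(e^{C|V|})$. Define
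$$u_0=\Theta^{-1/2},\qquad u_j(V)=-\Theta(V)^{-1/2}\int_0^1s^{j-1}\bigl(\Theta^{1/2}D^2u_{j-1}\bigr)(sV)\,ds.$$
By induction these sections satisfy bounds of the same kind.

Let $W_j(t)=\cF(\cD^j\cos(t\,\cdot))$. This distribution is a multiple of $|t|(t^2-r^2)_+^{j-(d+1)/2}$, defined by analytic continuation in the exponent. With $\Delta_0$ the positive Euclidean Laplacian, we have $(\partial_t^2+\Delta_0)W_j=jW_{j-1}$ and $\partial_rW_j=-\frac r2W_{j-1}$. The $u_j$ solve the resulting transport equations, so that
$$(\partial_t^2+D^2)\sum_{j=0}^Ju_jW_j=(D^2u_J)W_J.$$
The sum on the left has the same initial data as the kernel of $\cos(tD)$.

Fix $k>d$. For large $J$ the right hand side is of class $C^{2k}$ and is supported in $r\le|t|$. Its image under $(1+D^2)^k$ has $L^2$-norm $O(e^{C|t|})$. Duhamel's formula, the bound $\|D^{-1}\sin(tD)\|\le|t|$ and Sobolev's inequality show that the kernel of $\cos(tD)$ differs from the sum by $O(e^{C|t|})$. Integrating against $\widehat h(t)/2\pi$ gives the lemma.
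\end{proof}

Fix an even, strictly positive Schwartz function $w$ of integral one, with $\widehat w$ supported in $[-1,1]$. For $S,R\ge1$ put
$$w_R(v)=Rw(Rv),\qquad h_{S,R}=1_{[-S,S]}*w_R.$$

\begin{lem}\label{kernel}
For $h=h_{S,R}$ we have
$$\tr k_h(x,x)=c_\sigma S^d+O(e^{CR}S^{d-2}),\qquad |k_h(x,y)|\ll e^{CR}S^d(1+S\dist(x,y))^{-2}.$$
\end{lem}

\begin{proof}
We have $\|\widehat h\|_{L^1}\ll\log(2SR)$ and $h'(\mu)=w_R(\mu+S)-w_R(\mu-S)$. Let $j\ge1$. For $\mu\ge S/2$ we get $\cD^jh(\mu)\ll R^j\mu^{-j}(1+R|\mu-S|)^{-d-2}$. For $0\le\mu\le S/2$ we get $\cD^jh(\mu)\ll R^{2j}S^{-2}$, since $h$ is even. Hence $\cF(\cD^jh)\ll R^{2j}S^{d-2}$. As $d\ge3$, Lemma \ref{hadamard} gives
$$k_h(x,y)=u_0(x,y)\cF h(r)+O(e^{CR}S^{d-2}).$$

Since $w$ is even,
$$h(\mu)=\int_\R\sgn(S+v)\,1_{\{|\mu|\le|S+v|\}}\,w_R(v)\,dv.$$
The first moment of $w_R$ vanishes, so $\dim\sigma\cdot\cF h(0)=c_\sigma S^d+O(S^{d-2})$. The Fourier transform of a ball of radius $s$ is $O(s^d(1+sr)^{-(d+1)/2})$, and $(d+1)/2\ge2$. Hence $\cF h(r)\ll S^d(1+Sr)^{-2}$. Finally, $S^{d-2}\ll R^2S^d(1+Sr)^{-2}$ for $r\le R$.
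\end{proof}

\begin{prop}\label{local}
Fix $b>0$. Uniformly for measurable sets $Y\subset Y(T^b)$ we have, as $T\to\infty$,
$$\nu_Y([0,T])=c_\sigma\vol(Y)T^d+O(T^{d-1}/\log T).$$
\end{prop}

\begin{proof}
We insert $h_{S,R}$ in (\ref{pretrace}) and apply Lemma \ref{kernel}. We group the non-central elements according to the ranges $r\le1/S$, $2^j/S<r\le2^{j+1}/S$ and $1\le r\le R$ of $r=\dist(x,\gamma x)$. Proposition \ref{mean} then gives, for all $S,R\ge1$,
$$\int h_{S,R}\,d\nu_Y=c_\sigma\vol(Y)S^d+O\bigl(e^{CR}(\log T)^lS^{d-2}\log^2(2S)\bigr).$$
Take $R=\varepsilon\log T$ with $\varepsilon$ so small that the error term is $O(T^{1/3}S^{d-5/3})$.

The function $h_{S+1/R,R}-h_{S,R}$ is non-negative, and on $[S,S+1/R]$ it is at least $\min_{[-1,1]}w$. Hence
$$\nu_Y([S,S+1/R])\ll S^{d-1}/R+T^{1/3}S^{d-5/3},\qquad S\ge1.$$
Using $h_{2,R}$ we also get $\nu_Y([0,1])\ll T^{1/3}$. For $\mu\ge0$ we have
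$$|h_{T,R}(\mu)-1_{[0,T]}(\mu)|\ll(1+R|\mu-T|)^{-d-2}.$$
Summing over intervals of length $1/R$, we see that the integral of the right hand side against $\nu_Y$ is $O(T^{d-1}/R+T^{d-4/3})$. This proves the proposition.
\end{proof}

From now on we fix $b$ such that $bc\ge4$ for the constants $c$ in (Y2) and Lemma \ref{cusp}. Put
$$\cM(T)=\nu^{\nc}_{Y(T^b)}([0,T]).$$
Lemma \ref{cusp} gives $\nu^{\cu}_{Y(T^b)}([0,T])=N(T)(1+O(T^{-2}))$. Proposition \ref{local} therefore implies that $N(T)\ll T^d$, and we obtain the following theorem.

\begin{theo}\label{formula}
For every $\Gamma$ commensurable with $\bG(\Z)$ we have
$$N(T)+\cM(T)=c_\sigma\vol(\Gamma\ba X)T^d+O(T^{d-1}/\log T).$$
\end{theo}

We close this section with an estimate which will be needed in section 5. For $T\ge1$ put $B_T=w(D/T)$.

\begin{lem}\label{decay}
Let $B$ be a bounded operator on $L^2(X,E_\sigma)$ which commutes with $G$. The kernel $k$ of $B_TBB_T$ satisfies
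$$|k(x,y)|\ll\|B\|\,T^d\,(1+T\dist(x,y))^{-1/2}.$$
\end{lem}

\begin{proof}
The kernel $B_T(x,y)$ vanishes for $\dist(x,y)>1/T$. By Lemma \ref{kernel} with $R=1$, the spectral function of $D$ on $X$ is $O((1+\mu)^d)$ on the diagonal. Hence $\|B_T(\cdot,y)\|^2_{L^2}\ll T^d$.

We may take $y=o$. Put $f=B(B_T(\cdot,o))$, so that $\|f\|^2\ll\|B\|^2T^d$ and $k(\cdot,o)=B_Tf$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{bessel}
|k(x,o)|^2\ll T^d\int_{B(x,1/T)}|f|^2.
\end{equation}
With the Hilbert--Schmidt norm, the left hand side is constant on the orbit $Kx$.

Write $x=\exp(V)o$. The mean of $\Ad(k)V$ over $k\in K$ is zero. So the orbit contains a point at distance at least $|V|$ from $x$. Being connected, it contains $\gg1+T|V|$ points with mutual distances at least $3/T$. The balls of radius $1/T$ around these points are disjoint, and the lemma follows by summing (\ref{bessel}) over them.
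\end{proof}

\section{The heat trace}

Let $e_t$ be the kernel of $\exp(-tD^2)$ on $X$, and put $\kappa(t)=\tr e_t(o,o)$. For $0<t\le1/2$ we have
$$|e_t(x,y)|\ll t^{-d/2}e^{-c\dist(x,y)^2/t}$$
\cite[Proposition 2.2]{Mu1}. By (\ref{pretrace}) and Proposition \ref{mean}, it follows that for every measurable $Y\subset Y(H)$
\begin{equation}\label{heat}
\int e^{-t\mu^2}d\nu_Y(\mu)=\vol(Y)\kappa(t)+O\bigl(t^{1-d/2}\log(1/t)(\log H)^l\bigr).
\end{equation}
The next proposition holds for any $\bG\neq\SL_2$. It passes from the heat trace to the counting function without loss in the exponent.

\begin{prop}\label{transfer}
Let $0<\vartheta<2$, and suppose that as $t\to0$
$$\sum_je^{-t\mu_j^2}\ge\vol(\Gamma\ba X)\kappa(t)-O(t^{-(d-\vartheta)/2}).$$
Then $\cM(T)\ll T^{d-\vartheta}$.
\end{prop}

\begin{proof}
Let $t=T^{-2}$ and $Y=Y(T^b)$. Lemma \ref{cusp} and the bound $N(S)\ll1+S^d$ give
$$\int e^{-t\mu^2}d\nu^{\cu}_Y=\sum_je^{-t\mu_j^2}+O(T^{d-2}).$$
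Subtracting this from (\ref{heat}), we get $\int e^{-t\mu^2}d\nu^{\nc}_Y\ll T^{d-\vartheta}$. Since $\nu_Y^{\nc}$ is positive, this integral is at least $e^{-1}\cM(T)$.
\end{proof}

For the rest of this section let $\bG=\SL_n$, $n\ge3$, and let $\Gamma=\Gamma(N)$ be the principal congruence subgroup of level $N\ge3$. We use the trace formula for $\GL_n$. As a space with an action of $\SL_n(\R)$, the quotient $\GL_n(\Q)\ba\GL_n(\A)^1/K(N)$ is the union of $\varphi(N)$ copies of $\Gamma\ba G$.

Let $\sigma'$ be the representation of $\mathrm O(n)$ induced from $\sigma$. It has at most two irreducible constituents. Let $f_t$ be the test function on $\GL_n(\A)^1$ which at infinity is the trace of the heat kernel of $D^2$ for $\sigma'$, and which at the finite places is the normalized characteristic function of $K(N)$. Up to scalar factors tending to one, it is the sum of the functions $\phi^1_t$ of \cite[\S6]{Mu1} attached to the constituents of $\sigma'$. By Frobenius reciprocity, the traces formed with $f_t$ are $\varphi(N)$ times the corresponding traces of $\exp(-tD^2)$ in $L^2(\Gamma\ba G,\sigma)$.

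We need three results from the literature.

\noindent{\bf 1.} {\it The geometric side} \cite{FL1}. Let $f$ be a smooth function of level $K(N)$ all of whose derivatives are integrable. Let $\mathsf T$ be Arthur's truncation parameter, and let $\mathsf d(\mathsf T)=\min_\alpha\langle\alpha,\mathsf T\rangle$ be sufficiently large. The integral of $\sum_{\gamma\in\GL_n(\Q)}f(x^{-1}\gamma x)$ over Arthur's truncated domain equals
$$J^{\mathsf T}(f)+O\bigl(\|f\|_*(1+\|\mathsf T\|)^Ce^{-\mathsf d(\mathsf T)}\bigr).$$
Here $J^{\mathsf T}(f)$ is a polynomial in $\mathsf T$ of bounded degree, and $\|f\|_*$ is a finite sum of $L^1$-norms of derivatives of $f$. At a fixed point $\mathsf T_0$ this polynomial takes the value $J(f)$ of the trace formula. The spectral expansion of $J(f)$ is valid for such $f$ \cite{FLM}. By \cite[Proposition 2.1]{Mu1} we have $\|f_t\|_*\ll t^{-C}$.

\noindent{\bf 2.} {\it The spectral side} \cite[Proposition 6.1]{Mu1}. The value $J(f_t)$ is the trace of $f_t$ on the discrete spectrum plus finitely many terms attached to proper Levi subgroups $M$. Each of these is $O(t^{-(m+m')/2-\varepsilon})$, where $m$ is the dimension of the symmetric space of $M(\R)^1$ and $m'\le\dim(A_M/A_{\GL_n})$. The unipotent radical of a proper parabolic subgroup has dimension at least $n-1$. Hence $m+m'\le d-(n-1)\le d-2$.

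\noindent{\bf 3.} {\it The residual spectrum.} The proof of \cite[Lemma 3.3]{Mu1} bounds the number of residual eigenvalues $\le\lambda$ by a constant times $\sum(1+\lambda^{d_m/2})^k$. The sum is over the factorizations $n=km$ with $k\ge2$, and $d_m=m(m+1)/2-1$. Since
$$kd_m=\frac{n(m+1)}2-k\le\frac{n(n+2)}4-2\le d-2,$$
we get
\begin{equation}\label{residual}
N^{\Gamma(N)}_{\mathrm{res}}(\lambda,\sigma)\ll1+\lambda^{(d-2)/2}.
\end{equation}

\begin{prop}\label{slheat}
For $\Gamma=\Gamma(N)\subset\SL_n(\Z)$ with $n,N\ge3$, and every $\varepsilon>0$, we have
$$\sum_je^{-t\mu_j^2}=\vol(\Gamma\ba X)\kappa(t)+O(t^{1-d/2-\varepsilon}).$$
\end{prop}

\begin{proof}
Take $\mathsf T=\mathsf T_0+\tau\mathsf T_1$, where $\langle\alpha,\mathsf T_1\rangle=1$ for all simple roots and $\tau$ is large. The truncated domain meets each copy of $\Gamma\ba G$ in the preimage of one set $Y_\tau\subset\Gamma\ba X$. On a Siegel set it is defined by the inequalities $\langle\varpi,\log a\rangle\le\langle\varpi,\mathsf T\rangle$ for the fundamental weights $\varpi$ \cite[\S2.1]{FL1}. Hence $Y_\tau\subset Y(e^{C\tau})$, and the complement of $Y_\tau$ has volume $O(e^{-c\tau})$.

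The truncated integral of the kernel is $\varphi(N)\int e^{-t\mu^2}d\nu_{Y_\tau}$. By (\ref{heat}), the polynomial
$$\Pi_t(\tau)=\varphi(N)^{-1}J^{\mathsf T_0+\tau\mathsf T_1}(f_t)-\vol(\Gamma\ba X)\kappa(t)$$
therefore satisfies
$$\Pi_t(\tau)\ll t^{1-d/2}\log(1/t)\,\tau^l+t^{-C}e^{-c\tau}.$$
Let $\tau_0$ be a sufficiently large fixed multiple of $\log(1/t)$. Then $\Pi_t\ll t^{1-d/2-\varepsilon}$ on $[\tau_0,2\tau_0]$. For polynomials of bounded degree, the value at $0$ is bounded by a constant times the maximum on $[\tau_0,2\tau_0]$, and by scaling the constant does not depend on $\tau_0$. Thus $\Pi_t(0)\ll t^{1-d/2-\varepsilon}$.

On the other hand, the bound for the spectral side and (\ref{residual}) show that
$$\varphi(N)^{-1}J(f_t)=\sum_je^{-t\mu_j^2}+O(t^{1-d/2-\varepsilon}).$$
The proposition follows.
\end{proof}

\section{Hecke operators}

We return to a general group $\bG\neq\SL_2$, and we assume the hypothesis of Theorem \ref{thB}(b). Our aim is the following estimate.

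\begin{prop}\label{amplified}
For $T,H\ge2$ and all sufficiently large $L$ we have
$$\nu^{\nc}_{Y(H)}([0,T])\ll T^dL^{-1}(\log L)^3+T^{d-1/2}(HL)^C.$$
\end{prop}

\subsection{}
If $\Gamma$ contains a congruence subgroup, put $\widehat G=\bG(\A_f)$. Otherwise $G$ has real rank at least two, and we let $\widehat G$ be the completion of $\bG(\Q)$ in the topology defined by all arithmetic subgroups. Since $\bG$ is isotropic, the congruence kernel is central by Raghunathan's theorems \cite{Ra1}, \cite{Ra2}. It is therefore finite \cite[Theorem 2]{PR}. In both cases we have a central extension
$$1\to\Xi\to\widehat G\to\bG(\A_f)\to1$$
with $\Xi$ finite, and $\bG(\Q)$ is a dense subgroup of $\widehat G$. In the congruence case $\Xi$ is trivial, and all references to lifts below can be ignored.

By (\ref{mono}) we may assume that $\Gamma=\bG(\Q)\cap U$, where $U\subset\widehat G$ is a compact open subgroup which maps isomorphically onto a product $\prod U_p$ that stabilizes $\cL\otimes\widehat\Z$. Then
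$$\Gamma\ba G=\bG(\Q)\ba(G\times\widehat G)/U.$$
We decompose the functions on this space under $\Xi$ and treat each character $\omega$ of $\Xi$ separately. The adelic points of unipotent subgroups lift uniquely to the extension, compatibly with their rational points, and the theory of constant terms and Eisenstein series applies \cite{MW}.

For a standard maximal parabolic subgroup $P=MN_P$ of $\bG$, fix a nonzero dominant cocharacter $y_P$ of $\bS$ which is central in $M$. Choose a compact set $\Omega\subset\widehat G$ whose image maps onto $P(\A_f)\ba\bG(\A_f)$ for all these $P$. The group $U'=\bigcap_{g\in\Omega}gUg^{-1}$ is open.

Fix a maximal $\Q$-torus $\bT\supset\bS$ with absolute Weyl group $W$. Put $k=2|\Xi|$, and choose a multiple $N$ of $k$ with the following two properties.
\begin{enumerate}
\item[(i)] For $p\nmid N$, the group $\bG$ and the subgroups just chosen have good reduction at $p$, and $U_p=\bG(\Z_p)$.
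\item[(ii)] For every $P$, the image of $U'$ contains $y_P(u)$ for all $u\in\widehat\Z^\times$ with $u\equiv1\bmod N$.
\end{enumerate}
Let $\cP$ be the set of primes $p\le L$ which are congruent to $1$ modulo $N$ and split completely in the splitting field of $\bT$. By Chebotarev's theorem, $|\cP|\gg L/\log L$.

\subsection{}
Let $p\in\cP$. Denote by $\widetilde G_p$ the preimage of $\bG(\Q_p)$ in $\widehat G$, and by $K_p\subset U$ the lift of $U_p$. Since $\bG(\Q_p)$ is perfect, $\widetilde G_p$ commutes with the preimage of the group of adeles away from $p$. Since $p\nmid|\Xi|$, the group $K_p$ is compatible with the lifts of unipotent subgroups.

Let $\cH_p$ be the algebra of compactly supported bi-$K_p$-invariant functions on $\widetilde G_p$ which transform under $\Xi$ by $\omega^{-1}$. We normalize the measure by $\vol(\Xi K_p)=1$, and we denote the unit element by ${\bf 1}$. The algebras $\cH_p$ act on the $\omega$-part of $L^2(\Gamma\ba G,\sigma)$ and commute with each other.

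For $y\in X_*(\bT)$ choose a lift $t_y\in\widetilde G_p$ of $y(p)$. All commutators in the preimage $\widetilde T_p$ of $\bT(\Q_p)$ lie in $\Xi$. By the choice of $k$, the element $t_y^k$ is therefore independent of the lift and central in $\widetilde T_p$, and $y\mapsto t_y^k$ is a $W$-equivariant homomorphism. Let $[y]$ be the element of the Hecke algebra of $\widetilde T_p$ which is supported on $\Xi t_y^k(K_p\cap\widetilde T_p)$ and has value one at $t_y^k$. Then $[y][y']=[y+y']$.

The Satake transform
$$\cS f(t)=\delta^{1/2}(t)\int f(tn)\,dn$$
is a $*$-isomorphism from $\cH_p$ onto the $W$-invariants of the Hecke algebra of $\widetilde T_p$, and $\cH_p$ is commutative. For trivial $\omega$ this is classical \cite{Mac}. In general it is \cite[Theorem 10.1]{Mc}. That theorem applies because $2|\Xi|$ divides $p-1$, and because by the theorem of Moore and Matsumoto the cover defined by $\omega$ is given on each simple factor by a power of the Hilbert symbol (see \cite[\S4.1]{PR}). In particular, every $W$-invariant linear combination of the $[y]$ is a Satake transform.

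\begin{lem}\label{norms}
Fix $r>0$. Let $f\in\cH_p$ be such that $\cS f(t_y)=0$ for $|y|>r$. Then $f(t_y)=0$ for $|y|>r$, and, uniformly in $p$,
$$\|f\|_2^2\asymp\sum_y|\cS f(t_y)|^2.$$
\end{lem}

\begin{proof}
The algebra $\cH_p$ has a basis of functions $\tau_y$, indexed by certain dominant $y$, where $\tau_y$ is supported on $\Xi K_pt_yK_p$ and $\tau_y(t_y)=p^{-\langle\rho,y\rangle}$. The function $|\tau_y|$ is the corresponding element for the linear group $\bG(\Q_p)$. By Macdonald's formulas \cite{Mac}, we have $\|\tau_y\|_2\asymp1$. Moreover, $\cS|\tau_y|$ is supported in the convex hull of $Wy$, and its values are bounded independently of $p$. The same then holds for $\cS\tau_y$.

In the integral for $\cS\tau_y(t_y)$, the elements $t_yn$ in the support are those of the form $n't_y$ with $n'\in K_p$ unipotent. So there is no cancellation, and $\cS\tau_y(t_y)=1$. The matrix $(\cS\tau_y(t_{y'}))$ is thus unipotent and triangular for the dominance order. This gives the first assertion. Its part with $|y|,|y'|\le r$ has bounded size and bounded entries, and hence has a bounded inverse. This gives the second.
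\end{proof}

Fix $P$, and write $y=y_P$ and $m=|Wy|$. Define $Q_p(z)=\sum_{j=0}^mz^jQ_{p,j}\in\cH_p[z]$ by
$$\cS Q_p(z)=\prod_{y'\in Wy}(z-[y']).$$

\begin{lem}\label{amplifier}
There exist $0<\eta<1$ and $c>0$ with the following property. For all $p\in\cP$ and $z\in\C^\times$ there is a selfadjoint element $\theta_{p,z}\in\cH_p$ such that:
\begin{enumerate}
\item[(i)] $\theta_{p,z}(1)=0$ and $\|\theta_{p,z}\|_2\ll1$;
\item[(ii)] $\theta_{p,z}(t_{y'})=0$ for $|y'|>C$, where $C$ depends only on $\bG$;
\item[(iii)] $\chi(\theta_{p,z})\ge c$ for every $*$-character $\chi$ of $\cH_p$ which satisfies $\chi(Q_p(z'))=0$ for some $z'$ with $|z'/z-1|\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $f=\max(1,|z|)^{-m}Q_p(z)$. The norm of the coefficient vector of $\prod(z-[y'])$ is a continuous nowhere vanishing function of $z$. It does not depend on $p$, and it is asymptotic to $|z|^m$ at infinity. Lemma \ref{norms} therefore gives $\|f\|_2\asymp1$ and $\|Q_{p,j}\|_2\ll1$.

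If $\chi$ is as in (iii), then
$$|\chi(f)|^2=\max(1,|z|)^{-2m}\Bigl|\sum_j(z^j-z'^j)\chi(Q_{p,j})\Bigr|^2\le C_1\eta^2\sum_j|\chi(Q_{p,j})|^2,$$
where $C_1$ depends only on $m$. Define
$$\theta_{p,z}=c_{p,z}{\bf 1}-f*f^*+C_1\eta^2\sum_jQ_{p,j}*Q_{p,j}^*,\qquad c_{p,z}=\|f\|_2^2-C_1\eta^2\sum_j\|Q_{p,j}\|_2^2.$$
Then $\theta_{p,z}(1)=0$ and $\chi(\theta_{p,z})\ge c_{p,z}$. For small $\eta$ we have $c_{p,z}\asymp1$. The Satake transform of $\theta_{p,z}$ has bounded support and bounded coefficients, so the other assertions follow from Lemma \ref{norms}.
\end{proof}

\subsection{}
Let $\hf=i\mathfrak t\oplus\mathfrak a$ be the real form of a maximally split Cartan subalgebra, where $\mathfrak a\subset\pf$ contains the Lie algebra of $A$. We regard $y_P$ as an element of $\hf$, and infinitesimal characters as $W$-orbits of elements $\Lambda\in\hf_\C^*$.

Consider an irreducible unitary representation of $G$ whose tensor product with $V_\sigma$ has a nonzero $K$-fixed vector. Let $\Lambda$ be its infinitesimal character and $\mu$ the corresponding eigenvalue of $D$. Then
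\begin{equation}\label{infchar}
|\Re\Lambda|\ll1,\qquad|\Im\Lambda|\ll1+\mu.
\end{equation}
Indeed, in the Langlands classification the discrete parameter is bounded in terms of $\sigma$, and the real part of the continuous parameter is bounded by unitarity \cite[Ch.~IV, \S5]{BW}. The second bound then follows from the formula for the Casimir eigenvalue.

The next lemma is the relation of Lindenstrauss and Venkatesh \cite{LV} in our setting.

\begin{lem}\label{relation}
Let $\phi$ be a non-cuspidal automorphic form on $\Gamma\ba G$ which transforms under $\Xi$ by $\omega$ and has infinitesimal character $\Lambda$. Suppose that each $\cH_p$, $p\in\cP$, acts on $\phi$ by a character $\chi_p$. Then there are $P$ and $s\in\{\langle\Lambda,y'\rangle:y'\in Wy_P\}$ such that, for the polynomials $Q_p$ attached to $P$,
$$\chi_p\bigl(Q_p(p^{-ks})\bigr)=0\qquad\text{for all }p\in\cP.$$
\end{lem}

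\begin{proof}
Choose $P=MN_P$ such that the constant term $\phi_P$ is not zero, and put $y=y_P$. Let $\partial$ be the derivative along left translation by $\exp(ty)\in G$. By the Harish-Chandra homomorphism, $\phi_P$ is annihilated by
$$\prod_{y'\in Wy}\bigl(\partial-\langle\rho_P,y\rangle-\langle\Lambda,y'\rangle\bigr).$$
So the span of these translates of $\phi_P$ has finite dimension, and it contains a function $\psi\ne0$ with
$$\psi(\exp(ty)g)=e^{t(s+\langle\rho_P,y\rangle)}\psi(g)$$
for some $s$ as in the statement. The function $\psi$ is left invariant under $M(\Q)N_P(\A)$ and right invariant under $U$. The algebra $\cH_p$ acts on it by $\chi_p$.

Let $p\in\cP$. In $\widehat G$ we have $y(p)=t_yv$, where $v$ is a lift of $y(u)$ and $u$ is the idele with $u_p=1$ and $u_\ell=p$ for $\ell\ne p$. By the choice of $N$ we have $v\in\Xi U'$, and hence $v^k\in U'$. Moreover, $v^k$ is central in the preimage of $M(\A_f)$ and normalizes $N_P(\A_f)$. Every element of $\widehat G$ has the form $nmg$, with $n\in N_P(\A_f)$, $m$ in the preimage of $M(\A_f)$, and $g\in\Omega$. Since $g^{-1}v^kg\in U$, it follows that $\psi$ is left invariant under $v^k$. It is also left invariant under the rational element $y(p)^k$. Hence
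$$\psi(t_y^kg)=p^{-k(s+\langle\rho_P,y\rangle)}\psi(g)=p^{-ks}\,\delta_P^{1/2}(t_y^k)\,\psi(g).$$

Let $\widetilde M_p$ be the preimage of $M(\Q_p)$. By the Iwasawa decomposition there is an element $g^p$, with trivial component at $p$, such that $\psi^\flat(m)=\delta_P^{-1/2}(m)\psi(g^pm)$ is a nonzero function on $\widetilde M_p$. For $f\in\cH_p$, the constant term
$$f_P(m)=\delta_P^{1/2}(m)\int_{N_P(\Q_p)}f(mn)\,dn$$
acts on $\psi^\flat$ by $\chi_p(f)$. The element $t_y^k$ is central in $\widetilde M_p$. It defines an element $\zeta$ of the Hecke algebra of $\widetilde M_p$, which acts on $\psi^\flat$ by $p^{-ks}$.

The Satake transform of $\widetilde M_p$ is injective, by triangularity. It takes $f_P$ to $\cS f$ and $\zeta$ to $[y]$. Since $[y]$ is a root of $\cS Q_p$, we get $\sum_j(Q_{p,j})_P*\zeta^j=0$. Applying this to $\psi^\flat$ proves the lemma.
\end{proof}

\subsection{}
We now localize the parameter $s$. By (\ref{infchar}) there is a constant $c_1$ such that the numbers $\langle\Lambda,y'\rangle$ have real part at most $c_1$ and imaginary part at most $c_1T$ in absolute value, whenever $\mu\le T$. The bound for the real part holds for all $\mu$.

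Let $\Phi$ be the Laplace transform of a function in $C_c^\infty(\R)$, chosen so that $|\Phi(s)|\ge1$ for $|\Re s|\le c_1$ and $|\Im s|\le1$. A suitably normalized bump function of small support will do. Let $\Sigma$ be the set of points $s_0$ of the grid $\frac{\eta}{4k\log L}\Z[i]$ with $|\Re s_0|\le c_1+1$ and $|\Im s_0|\le c_1T+1$. For $s_0\in\Sigma$ and $1\le j\le m$ put
$$a_{s_0,j}(\Lambda)=\sum_{y'\in Wy}\Phi\bigl(\langle\Lambda,y'\rangle-i\Im s_0\bigr)^j.$$
Since $\Phi$ decays rapidly in vertical strips, we have for all $\Lambda$ as in (\ref{infchar})
\begin{equation}\label{overlap}
\sum_{s_0\in\Sigma}\sum_j|a_{s_0,j}(\Lambda)|^2\ll(\log L)^2.
\end{equation}
By Newton's identities, $m$ complex numbers are all small if their first $m$ power sums are small. Hence
\begin{equation}\label{newton}
\sum_j|a_{s_0,j}(\Lambda)|^2\gg1\qquad\text{if }|\langle\Lambda,y'\rangle-s_0|\le1\text{ for some }y'\in Wy.
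\end{equation}

Each $a_{s_0,j}$ is the Laplace transform of a $W$-invariant measure on $\hf$ which is supported in a fixed ball. Arthur's multiplier theorem \cite[Theorem III.4.2]{Ar} states that for such a function $a$ and a $K$-finite $f\in C_c^\infty(G)$ there is a $K$-finite $f_a\in C_c^\infty(G)$ with $\pi(f_a)=a(\Lambda_\pi)\pi(f)$ for all irreducible admissible $\pi$. The radius of the support grows at most by the radius of the ball. We apply this to the matrix entries of the kernel of $B_T=w(D/T)$. We obtain equivariant operators $A_{s_0,j}$ which act in unitary representations by $a_{s_0,j}(\Lambda)w(\mu/T)$, and whose kernels are supported within a fixed distance of the diagonal. Put
$$G_{s_0}=\sum_jA_{s_0,j}A_{s_0,j}^*,\qquad\Theta_{s_0}=\sum_{p\in\cP}\theta_{p,p^{-ks_0}},\qquad\cA_P=\sum_{s_0\in\Sigma}G_{s_0}\Theta_{s_0}^2.$$
The operator $\cA_P$ is non-negative on the $\omega$-part of $L^2(\Gamma\ba G,\sigma)$. We extend it by zero to the other parts.

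\begin{proof}[Proof of Proposition \ref{amplified}]
By the theory of Eisenstein series \cite{La}, \cite{MW}, the orthogonal complement of the cusp forms is a direct integral of finite-dimensional Hilbert spaces. Their elements come from unitary representations with an infinitesimal character, and they are realized as non-cuspidal automorphic forms. In each fibre the algebras $\cH_p$ can be diagonalized simultaneously, with $*$-characters as eigenvalues.

Consider a joint eigenvector with $\mu\le T$. Let $P$ and $s$ be given by Lemma \ref{relation}, and let $s_0\in\Sigma$ be nearest to $s$. Then $|p^{-k(s-s_0)}-1|\le\eta$ for all $p\in\cP$. By Lemma \ref{amplifier}, the eigenvalue of $\Theta_{s_0}$ is $\gg|\cP|$. By (\ref{newton}), the eigenvalue of $G_{s_0}$ is $\gg1$. So $\sum_P\cA_P\gg|\cP|^2$ on the non-cuspidal spectrum with $\mu\le T$ in the $\omega$-part. With $Y=Y(H)$ we conclude that
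\begin{equation}\label{positivity}
|\cP|^2\,\nu^{\nc}_Y([0,T])\ll\sum_\omega\sum_P\Tr(1_Y\cA_P1_Y).
\end{equation}

Fix $\omega$ and $P$. For $p,p'\in\cP$ let $F_{p,p',s_0}$ be the bi-$U$-invariant function on $\widehat G$ which represents $\theta_{p,p^{-ks_0}}\theta_{p',p'^{-ks_0}}$ on the $\omega$-part. Up to a constant, it is the product of these two functions if $p\ne p'$, and their convolution if $p=p'$, extended by invariance under $U$. Lemma \ref{amplifier} gives three properties of this function.
\begin{enumerate}
\item[(1)] It is bounded.
\item[(2)] If it does not vanish at $\gamma\in\bG(\Q)$, then the matrix of $\Ad\gamma$ in a basis of $\cL$ has a common denominator at most $L^C$.
\item[(3)] If $p\ne p'$, it vanishes on the center of $\bG(\Q)$. Indeed, a central element has $p$-component in $U_p$, and $\theta_{p,z}$ vanishes on $\Xi K_p$.
\end{enumerate}

Up to a constant factor, the trace in (\ref{positivity}) is
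$$\sum_{p,p'\in\cP}\int_Y\sum_{\gamma\in\bG(\Q)}\sum_{s_0\in\Sigma}F_{p,p',s_0}(\gamma)\tr\bigl(G_{s_0}(x,\gamma x)\gamma\bigr)\,dx.$$
For fixed $p$, $p'$ and $\gamma$, the operator $\sum_{s_0}F_{p,p',s_0}(\gamma)G_{s_0}$ on $X$ has the form $B_TBB_T$, where $B$ is a function of the infinitesimal character. By (1), (\ref{overlap}) and the Plancherel theorem, $\|B\|\ll(\log L)^2$. Lemma \ref{decay} shows that the sum over $s_0$ is
$$\ll(\log L)^2\,T^d\,(1+T\dist(x,\gamma x))^{-1/2}.$$
It vanishes unless $\dist(x,\gamma x)\ll1$.

By (3), the central elements contribute $O(|\cP|\,T^d(\log L)^2)$. For the other elements we cover $Y$ by the balls in (Y1). The center $x_0=qa$ of such a ball satisfies $\|\Ad x_0^{\pm1}\|\ll H$. So an element $\gamma$ which contributes on this ball has $\|\Ad\gamma\|\ll H^2$. By (2) there are $O((HL)^C)$ such elements, and each non-central one satisfies
$$\|\Ad(x_0^{-1}\gamma x_0)-1\|\gg(HL)^{-C}.$$
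By Lemma \ref{sublevel}, the integral of $(1+T\dist(x,\gamma x))^{-1/2}$ over the ball is $O(T^{-1/2}(HL)^C)$. The non-central elements therefore contribute $O(|\cP|^2T^{d-1/2}(HL)^C)$ in total. We insert these bounds in (\ref{positivity}) and use $|\cP|\gg L/\log L$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thA}]
Since $n\ge3$, the group $\Gamma$ contains some $\Gamma(N)$ with $N\ge3$ \cite{BLS}. Propositions \ref{slheat} and \ref{transfer} give $\cM(T)\ll T^{d-2+\varepsilon}$ for $\Gamma(N)$. By (\ref{mono}) the same bound holds for $\Gamma$. Theorem \ref{formula} now yields
$$N(T)=c_\sigma\vol(\Gamma\ba X)T^d+O(T^{d-1}/\log T),$$
which is (\ref{sharp}). The residual spectrum of $\Gamma$ is contained in that of $\Gamma(N)$. By (\ref{residual}) it is absorbed in the remainder.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Part (a) follows from Theorem \ref{formula}, because $\cM(T)\ge0$.

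For (b), let $2\le H\le T^b$ and $Y'=Y(T^b)\setminus Y(H)$. Proposition \ref{local} and (Y2) give
$$\nu_{Y'}^{\nc}([0,T])\le\nu_{Y'}([0,T])\ll T^dH^{-c}+T^{d-1}.$$
Together with Proposition \ref{amplified} we obtain
$$\cM(T)\ll T^dH^{-c}+T^{d-1}+T^dL^{-1}(\log L)^3+T^{d-1/2}(HL)^C.$$
We may assume that $C\ge1$ and $b\ge1$. Taking $H=L=T^{1/(8C)}$, we get $\cM(T)\ll T^{d-\delta}$ for some $0<\delta<1$. It depends only on $\bG$, because $c$ and $C$ do. Theorem \ref{formula} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By the arithmeticity theorem \cite{Mar}, there is a simply connected, almost $\Q$-simple, $\Q$-isotropic group $\bG$ such that $\bG(\R)$ is a finite cover of the identity component of the isometry group, and such that the preimage of $\Gamma$ is commensurable with $\bG(\Z)$. We apply Theorem \ref{thB}(b) to this preimage, with $\sigma$ trivial.
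\end{proof}

\end{document}
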